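\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{enumerate,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theononumber}{Theorem}
\newtheorem*{questnonumber}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Be}{\mathrm{B}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Hom}{\operatorname{Hom}}
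\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Differential fundamental groups of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the differential fundamental group of a smooth projective variety over an algebraically closed field of characteristic zero. It is the proalgebraic completion of the topological fundamental group, and it is also the fundamental group defined by Higgs bundles. Over $\Qbar$ the isomorphisms can be chosen compatibly with all morphisms of pointed varieties. This gives Riemann--Hilbert and Simpson correspondences over $\Qbar$ in every dimension, and answers a question of Bell and Wibmer for projective varieties.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the projective case of a question on linear differential equations over fields other than $\C$, raised by Bell and Wibmer in \cite[Section~1]{BW26}:

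\begin{questnonumber}
Let $X$ be a smooth connected variety over an algebraically closed subfield $k$ of $\C$. Is the differential fundamental group of $X$ isomorphic to the proalgebraic completion over $k$ of $\pi_1(X(\C))$?
\end{questnonumber}

The differential fundamental group $\pi^\dR(X,x)$ is the differential Galois group of the family of all regular singular integrable connections on $X$. For projective $X$ every connection is regular singular. When $k=\C$, the answer is given by the Riemann--Hilbert correspondence. For a field such as $\Qbar$, that correspondence does not descend, because a connection defined over $k$ usually has transcendental monodromy. Moreover, neither group commutes with extension of the base field (see \cite[10.35]{Del89}).

Write $\pi^\Be$ for the proalgebraic completion of the topological fundamental group, and $\pi^\Dol$ for the fundamental group of the category of semistable Higgs bundles with vanishing Chern classes. Our main result is the following (see Theorem~\ref{theo: main}):

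\begin{theononumber}
Let $k\subset\C$ be a countable algebraically closed field, and let $k'$ be any algebraically closed field containing $k$. For the pointed smooth connected projective varieties $(X,x)$ over $k$, there are isomorphisms of proalgebraic groups over $k'$
$$\pi^\dR(X_{k'},x)\simeq\pi^\Be(X_{k'},x)\simeq\pi^\Dol(X_{k'},x)$$
that are natural in $(X,x)$.
\end{theononumber}

Every variety in characteristic zero descends to such a field $k$, so this determines $\pi^\dR$ for all smooth projective varieties over algebraically closed fields of characteristic zero. In particular, it reduces the inverse differential Galois problem on such a variety to a question about its topological fundamental group (see Corollary~\ref{cor: applications}). The isomorphisms are not canonical. We do not treat non-proper varieties.

The proof rests on a specialization theorem. The moduli space of irreducible local systems on a curve over $k$ has three algebraic structures defined over $k$, named after Betti, de Rham and Dolbeault. Call a subset of a product of such spaces \emph{special} if it is constructible over $k$ in all three structures and stable under scaling of the Higgs field. For example, the locus of $E$ where $\dim H^i(X,\operatorname{Sym}^mE)$ takes a given value becomes special after restriction to an ample curve in $X$. A special variety can contain infinitely many smaller ones, and as $k$ is countable, these could a priori cover all of its $k$-points. We show that this never happens (see Theorem~\ref{theo: generic} for the relative version that we need):

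\begin{theononumber}
In each of the three algebraic structures, every nonempty special set has a $k$-point that lies in no special set of smaller dimension.
\end{theononumber}

The problem of identifying a differential Galois group over a general field of constants goes back to Matzat's conjecture, which predicts that the absolute differential Galois group of $k(x)$ is free. Bachmayr, Harbater, Hartmann and Wibmer proved this for countable $k$ of infinite transcendence degree in \cite{BHHW21a}, and for all $k$ of infinite transcendence degree in \cite{BHHW21b}. Feng and Wibmer \cite{FW22} reached the remaining fields, including $\Qbar$, by a theorem on specializations that preserve a given Galois group. Bell and Wibmer \cite{BW26} then answered the question above for the punctured projective line over a countable field. They report that essentially the only nontrivial cases known earlier, for $k\neq\C$, were the multiplicative group and elliptic curves. The unipotent analog holds in all dimensions by \cite[Section~10]{Del89}.

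The arguments for $k(x)$ solve embedding problems for a group that has no relations. In higher dimension the relations are unknown, and an isomorphism has to respect infinitely many cohomology jump loci at once. Controlling these is the purpose of the second theorem, which plays a role similar to that of the theorems of Andr\'e \cite{And96} and Maulik--Poonen \cite{MP12} on N\'eron--Severi groups. To prove it, we show that the Hitchin map makes every special variety into an integrable system. The smaller special varieties are then of two kinds. Those of the first kind are confined to a nowhere dense set, which is detected by the Fourier expansion of the metric along the Hitchin fibers. Those of the second kind come from a flat factor, and can be avoided by elementary arithmetic.

Several ingredients come from elsewhere. Special sets are a variant of Simpson's absolute constructible sets \cite{Sim93} (see also \cite{BuW20}). The use of the quaternionic structure to study them goes back to Deligne (see \cite[Section~3]{Sim97}), and the local geometry of hyperk\"ahler subvarieties is due to Gray \cite{Gra69} and Verbitsky \cite{Ver98}. The Fourier expansion and the functions $\chi_v$ of Section~\ref{subsec: flat} were suggested by \cite{GMN10}, although no prediction of that paper is used. Tannakian categories were treated as first order structures by Pillay and Wibmer \cite{PW21}.

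By tannakian duality, the main theorem can also be read as a statement about categories. For $k=k'=\Qbar$ it takes the following form.

\begin{theononumber}[Tannakian formulation]
For pointed smooth connected projective varieties $(X,x)$ over $\Qbar$, there are $\Qbar$-linear tensor equivalences between integrable connections on $X$, representations of $\pi_1(X(\C),x)$ over $\Qbar$, and semistable Higgs bundles on $X$ with vanishing Chern classes, compatible with fibers at $x$ and with pullbacks.
\end{theononumber}

\section{Preliminaries}

From now on, $k$ is a countable algebraically closed subfield of $\C$. A \emph{pointed variety} is a smooth connected projective variety over $k$ with a $k$-point. Dimensions are complex dimensions, and topological terms refer to the classical topology unless the Zariski topology is named. The letter $c$ denotes constants that may change from line to line.

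\subsection{Fundamental groups}

Let $(X,x)$ be a pointed variety and let $k'\supseteq k$ be algebraically closed. We consider three neutral tannakian categories over $k'$, which we call \emph{realizations} and index by $\bullet\in\{\Be,\dR,\Dol\}$. Their objects are, respectively,
\begin{itemize}
\item finite dimensional representations of $\pi_1(X(\C),x)$ over $k'$;
\item vector bundles on $X_{k'}$ with an integrable connection;
\item semistable Higgs bundles $(E,\theta)$ on $X_{k'}$ with vanishing rational Chern classes.
\end{itemize}
The fiber at $x$ is a fiber functor, and $\pi^\bullet(X_{k'},x)$ is its group of tensor automorphisms. A \emph{framed object} is an object together with a basis of its fiber. We use two theorems of Simpson.

\begin{enumerate}[(T1)]
\item Framed objects of rank $n$ are represented by a scheme $\cR_n^\bullet(X,x)$ of finite type over $k$ \cite{Sim94}. (The constructions of \cite{Sim94}, by Quot schemes and invariant theory, apply over $k$ and commute with field extension. The same holds for the moduli spaces below.)
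\item For $k'=\C$, the three categories are equivalent, compatibly with tensor products, pullbacks and fibers. On semisimple objects the equivalences are given by harmonic metrics. See \cite[Corollary~3.10, the discussion following it, and Section~6]{Sim92}.
\end{enumerate}

\subsection{Moduli spaces}

For a smooth projective curve $C$ over $k$ of genus at least two, let $\Mb_\bullet(C,n)$ be the moduli space of semisimple objects of rank $n$, and let $M_\bullet(C,n)$ be the smooth open subvariety of simple objects. We write $M_\bullet$ for a finite product of spaces $M_\bullet(C_i,n_i)$, and $\Mb_\bullet$ for the product of the $\Mb_\bullet(C_i,n_i)$. The empty product is allowed.

The correspondence (T2) induces homeomorphisms between the three spaces $\Mb_\bullet(\C)$ \cite{Sim94}. We therefore regard them as one topological space $\Mb\supseteq M$ with three algebraic structures over $k$. The three sets $M_\bullet(k)$ are different subsets of $M$. We need the following standard facts; see \cite{Hit87a, Hit87b, Sim92, Sim94} where no other reference is given.

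\begin{enumerate}[(M1)]
\item $M$ is a real analytic hyperk\"ahler manifold with metric $g$ and complex structures $I$, $J$, $K=IJ$. Here $I$ is the Dolbeault structure, and $J$ is both the de Rham and the Betti structure. The norm of a tangent vector is the $L^2$-norm of its harmonic representative $(\dot A,\dot\theta)$. We write $\omega_I,\omega_J,\omega_K$ for the K\"ahler forms, and $\Omega=\omega_J+i\omega_K$. The class of $\omega_I$ is a real multiple of a rational class, namely that of a determinant line bundle \cite{Qui85, BS06}.

\item The group $\C^*$ acts on $\Mb_\Dol$ by scaling the Higgs field, and $t^*\Omega=t\Omega$. Let $\xi$ be the real vector field generating the action of $\RR_{>0}$. The circle action generated by $I\xi$ is Hamiltonian for $\omega_I$, and its moment map $\mu$ is a multiple of $\|\theta\|^2_{L^2}$.

\item The Hitchin map $h=(\tr\theta^j)_j$ is a proper equivariant morphism from $\Mb_\Dol$ to a vector space on which $\C^*$ acts with positive weights. Its general fibers are Lagrangian, and all of its fibers in $M$ have pure dimension $\frac12\dim M$ \cite{Gin01}. We write $|h|$ for the supremum of the norms of the eigenvalues of $\theta$, with respect to fixed metrics on the curves.

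\item The space $\Mb$ is covered by the images of finitely many direct sum maps $\sigma\colon M'\to\Mb$, where $M'$ is again a product of spaces of simple objects. These maps are $\C^*$-equivariant, and are quasi-finite morphisms over $k$ in each realization. The map $h\circ\sigma$ is the Hitchin map of $M'$ followed by a finite morphism.

\item The moduli space of $t$-connections is a variety $\Mb_\Hod\to\mathbb{A}^1$ with fibers $\Mb_\Dol$ over $0$ and $\Mb_\dR$ over $1$, and with an algebraic $\C^*$-action lifting the standard one on $\mathbb{A}^1$. Harmonic metrics give a homeomorphism $\Mb_\Hod=\C\times\Mb$, compatible with direct sums, under which an element $s$ of the unit circle acts by $(t,z)\mapsto(st,sz)$. The complex structure on $\C\times M$ is that of the twistor space: the lines $\C\times\{z\}$ are holomorphic, and $\{t\}\times M$ has the holomorphic symplectic form
$$\Omega_t=\Omega-2t\,\omega_I-t^2\,\overline{\Omega}.$$
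The complement of $\{0\}\times h^{-1}(0)$ has a geometric quotient by $\C^*$, which is complete. See \cite[Sections 4, 10 and 11]{Sim97} and \cite{HKLR87}. (For a product we take the fiber product over $\mathbb{A}^1$. The hypotheses of Simpson's completeness criterion, that limits at $0$ exist and that the fixed locus is proper, are preserved by this operation.)
\end{enumerate}

For a tuple $\rho$ of matrix representations of the groups $\pi_1(C_i(\C))$, let $\|\rho\|\geq1$ be the largest operator norm of the images of fixed finite symmetric generating sets.

\begin{lemma}\label{lemma: estimates}
\begin{enumerate}[(a)]
\item Every smooth subvariety of $M_\Dol$ contained in a fiber of $h$ is isotropic for $\Omega$.
\item If $f$ is a coordinate of $h$ of weight $j$, then $|df|\leq c(1+|h|)^{j-1}$ on $M$.
\item At the point of $M$ represented by $\rho$ we have $|h|\leq c(1+\log\|\rho\|)$.
\end{enumerate}
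\end{lemma}

\begin{proof}
It suffices to treat a single factor $M(C,n)$.

(a) Since $h$ is equidimensional over a smooth base, each fiber, counted with multiplicities, is a limit of general fibers in the sense of currents. The wedge product of $\Omega$ with this current therefore vanishes, so the smooth locus of every fiber is isotropic. Isotropy passes to arbitrary subvarieties by \cite[Proposition~1.3.30]{CG97}.

(b) By Serre duality, $f=\int_C\tr(\theta^j)\nu$ for a fixed smooth form $\nu$. Hence
$$|df(\dot A,\dot\theta)|\leq c\,\sup|\theta|^{j-1}\,\|\dot\theta\|_{L^2},$$
where norms are taken for the harmonic metric. Now apply Simpson's estimate in the form $\sup|\theta|\leq c(1+|h|)$; see \cite[Proposition~2.1]{Moc16}.

(c) The functions $|h|$ and $\sum_j(\int_C|\tr\theta^j|^{2/j})^{1/2}$ on the Hitchin base are continuous, homogeneous of degree one, and positive away from $0$. So they are comparable, and $|h|\leq c\|\theta\|_{L^2}$. Up to a constant, $\|\theta\|_{L^2}^2$ is the least energy of a $\rho$-equivariant map from the universal cover of $C$ to $\operatorname{GL}_n(\C)/\mathrm{U}(n)$. Fix a triangulation of $C$, send the lifts of the vertices equivariantly into the orbit of the base point, and fill in by geodesic cones. As the target has nonpositive curvature, the resulting map has Lipschitz constant at most $c(1+\log\|\rho\|)$.
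\end{proof}

\section{Special sets and generic points}

The goal of this section is Theorem~\ref{theo: generic}, which produces generic $k$-points in the fibers of special sets. We begin with the formal properties of special sets, and then show that their fibers are integrable systems. Sections~\ref{subsec: translations} and~\ref{subsec: flat} deal with the two kinds of special subvarieties described in the introduction.

\subsection{Special sets}

\begin{defi}
A subset of $\Mb$ is \emph{special} if it is stable under $\C^*$ and is constructible and defined over $k$ in each of the three realizations. A \emph{special manifold} is a nonempty connected special subset of $M$ that is a locally closed real analytic submanifold.
\end{defi}

Diagonals are special. Special sets are preserved by Boolean operations and products, and by images and preimages under projections and direct sum maps. They are also preserved by closure, since the classical and Zariski closures of a constructible set agree.

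For $W\subseteq M_1\times\Mb_2$ and $a\in M_1$, we write $p$ for the first projection and $W_a\subseteq\Mb_2$ for the fiber. If $W$ is special, then $W_a$ is constructible in each realization. It is defined over $k$ in the realization $\bullet$ if $a\in M_{1,\bullet}(k)$.

\begin{lemma}\label{lemma: manifolds}
\begin{enumerate}[(a)]
\item A special manifold is a totally geodesic hyperk\"ahler submanifold of $M$, and is a smooth irreducible subvariety in each realization.
\item Every special subset of $M$ is a finite disjoint union of special manifolds.
\item If $Z\subseteq M_1\times M_2$ is a special manifold, then $\ker dp$ is a parallel subbundle of $TZ$. In particular, $p|_Z$ has constant rank and its fibers are hyperk\"ahler submanifolds.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The tangent spaces are stable under $I$ and $J$ on a dense set, hence everywhere. So we have a connected complex submanifold in each realization, and being constructible it is a smooth irreducible subvariety. Its second fundamental form $\mathrm{II}$ is complex bilinear for both $I$ and $J$. Thus $IJ\,\mathrm{II}(u,w)=\mathrm{II}(Iu,Jw)=JI\,\mathrm{II}(u,w)$, and $\mathrm{II}=0$.

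(b) Let $W$ be special and let $W^\circ$ be the set of points near which $W$ is a real analytic submanifold. By the first step of (a), in each realization $W^\circ$ is the set of points where $W$ is locally closed and smooth. So $W^\circ$ is special. Its connected components are its irreducible components, hence are defined over $k$, and they are stable under the connected group $\C^*$. Now use induction on the dimension.

(c) Both $TZ$ and $TM_2$ are parallel along $Z$ and stable under $I$ and $J$.
\end{proof}

By the lemma and (M4), special sets and their fibers have even dimension, which is the same in all realizations.

\begin{defi}
For $a\in M$, let $\dim(a)$ be the least dimension of a special set containing $a$. We call $a$ \emph{generic} in a special manifold $Z$ if $a\in Z$ and $\dim Z=\dim(a)$. For $(a,y)\in M_1\times M_2$ we put $\dim(y/a)=\dim(a,y)-\dim(a)$.
\end{defi}

Every point is generic in some special manifold, which can be chosen inside any given special set containing the point. Two generic points of $Z$ lie in the same special sets. Indeed, as $Z$ is irreducible, one of $Z\cap W$ and $Z\smallsetminus W$ has dimension less than $\dim Z$ for every special $W$.

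\begin{lemma}\label{lemma: dimension}
\begin{enumerate}[(a)]
\item If $W\subseteq M_1\times\Mb_2$ is special and $W_a\neq\emptyset$, then $\dim W_a+\dim(a)\leq\dim W$.
\item If $(a,y)$ is generic in $Z\subseteq M_1\times M_2$, then all nonempty fibers of $p|_Z$ have dimension $\dim(y/a)$. Consequently $\dim(y/a)\leq\dim W_a$ for every special set $W$ containing $(a,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we may assume by (M4) that $W$ is a special manifold. Then $\dim W-\dim W_a=\dim p(W)\geq\dim(a)$. For (b), let $a$ be generic in $Z_1$. The special set $Z\cap p^{-1}(Z_1)$ contains $(a,y)$, so it is dense in $Z$. Hence $p|_Z$ has rank exactly $\dim(a)$. For the last claim, choose $Z$ inside $W$.
\end{proof}

\subsection{The Hitchin map on special sets}

On an arbitrary symplectic subvariety of $M$, the Hitchin functions need not Poisson commute. On special sets they do, because their brackets are homogeneous of a degree that is too large for the metric to allow.

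\begin{prop}\label{prop: half}
Let $W\subseteq M_1\times\Mb_2$ be special and let $a\in M_1$. Then the image and the fibers of $h|_{W_a}$ have dimension at most $\frac12\dim W_a$.
\end{prop}

\begin{proof}
By (M4) and Lemma~\ref{lemma: manifolds}, we may assume that $W$ is a special manifold. Then $W_a$ is symplectic, so Lemma~\ref{lemma: estimates}(a) bounds the fibers.

Fix $w\in W$ above $a$. For $t\geq1$, let $T_t$ be the kernel of $dp$ on $T_{tw}W$. It is a quaternionic subspace, and it is the image of $T_1$ under the action of $t$. Let $f,f'$ be coordinates of $h$ of weights $j,j'$, and let $b(t)$ be the Poisson bracket of $df|_{T_t}$ and $df'|_{T_t}$ with respect to $\Omega|_{T_t}$. Since $\Omega$ has weight one,
$$b(t)=t^{j+j'-1}b(1).$$
On the other hand, $T_t$ is quaternionic, so Lemma~\ref{lemma: estimates}(b) gives
$$|b(t)|\leq c\,|df|\,|df'|\leq c\,t^{j+j'-2}.$$
Letting $t\to\infty$ shows that $b(1)=0$. So the differentials of the coordinates of $h$ span an isotropic subspace of $T_1^*$, and $dh|_{T_1}$ has rank at most $\frac12\dim T_1$.
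\end{proof}

\begin{cor}\label{cor: integrable}
Let $Z\subseteq M_1\times M_2$ be a special manifold, and let $a\in p(Z)$ be such that $p|_Z$ has rank $\dim(a)$. Let $Y$ be a connected component of $Z_a$, of dimension $2e$.
\begin{enumerate}[(a)]
\item All fibers of $h|_Y$ have pure dimension $e$.
\item On a dense Zariski open subset $Y^\circ\subseteq Y_\Dol$, the map $h$ is a smooth projective morphism $Y^\circ\to B$ with connected Lagrangian fibers, followed by a quasi-finite morphism. Here $B$ is a smooth connected variety.
\item If $M_1$ is a point, so that $Y=Z$, then $Z$ meets $h^{-1}(0)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) and the equality $\dim h(Y)=e$ follow from Proposition~\ref{prop: half}. Let $\overline Z$ be the closure of $Z$ in $M_1\times\Mb_2$ and put $\partial Z=\overline Z\smallsetminus Z$. This is a special set of dimension less than $\dim Z$, so $\dim(\partial Z)_a<2e$ by Lemma~\ref{lemma: dimension}(a). The boundary of $Y$ in $\Mb_2$ lies in $(\partial Z)_a$. By Proposition~\ref{prop: half}, the image and the fibers of $h$ on this boundary have dimension less than $e$.

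Hence $h|_Y$ is projective over a dense Zariski open subset of $h(Y)$, and (b) follows from generic smoothness and Stein factorization. In the situation of (c), the set $h(\overline Z)$ is closed and $\C^*$-stable, so it contains $0$. The fiber of $\overline Z$ over $0$ has dimension at least $e$, and so is not contained in $\partial Z$.
\end{proof}

\subsection{Translations along the fibers}\label{subsec: translations}

In this subsection and the next we fix $Z\subseteq M=M_1\times M_2$, $a$, $Y$ and $B$ as in Corollary~\ref{cor: integrable}, with $e>0$. Let $\Delta\subset B$ be a relatively compact coordinate ball, let $q\colon V\to\Delta$ be its preimage in $Y^\circ$, and put $A_b=q^{-1}(b)$.

Let $\Lambda=H_1(V,\ZZ)$ and $\Lambda_\RR=\Lambda\otimes\RR$. By the Arnold--Liouville theorem, the torus $\TT=\Lambda_\RR/\Lambda$ acts real analytically on $V$, preserving $I$ and $\Omega$, and simply transitively on each $A_b$. We write the action additively, and let $\eta_v$ be the vector field given by $v\in\Lambda_\RR$. Each fiber $A_b$ defines a complex structure $I_b$ on $\Lambda_\RR$.

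By Lemma~\ref{lemma: manifolds}(c), the orthogonal complement of $\ker dp$ in $TZ$ is parallel as well. So $Z$ is locally the hyperk\"ahler product of a leaf of this complement and a fiber of $p$. Along $\{a\}\times Y$, the map $dp$ identifies the complement with a fixed subspace of $T_aM_1$. Since $V$ is relatively compact, a small ball $U$ in this subspace carries a hyperk\"ahler structure for which
$$\Psi\colon U\times V\to Z,\qquad \Psi(u,y)=\exp_{(a,y)}(u),$$
is a local isomorphism of hyperk\"ahler manifolds. We pull back $\xi$ and the Hitchin map $h$ of $M$ along $\Psi$, and let $\TT$ act on $U\times V$ through the second factor. Put
$$\zeta_v=\Omega(\xi,\eta_v).$$

\begin{lemma}\label{lemma: periods}
The function $\zeta_v$ is the pullback of a holomorphic function on $\Delta$, and
\begin{equation}\label{eq: zeta}
dh(\eta_v)=0,\qquad d\zeta_v=-\iota_{\eta_v}\Omega,\qquad \xi\zeta_v=\zeta_v.
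\end{equation}
It is locally constant on each fiber of $h$. The map $v\mapsto d\zeta_v(b)$ is a complex linear isomorphism $(\Lambda_\RR,I_b)\to T_b^*\Delta$.
\end{lemma}

\begin{proof}
The maps $h$ and $\zeta_v$ are holomorphic, so they are constant on the compact fibers $\{u\}\times A_b$. In particular $dh(\eta_v)=0$. Let $\lambda$ be the $\TT$-average of $\iota_\xi\Omega$. Then $d\lambda=\Omega$ and $\lambda(\eta_v)=\zeta_v$, and Cartan's formula gives $d\zeta_v=-\iota_{\eta_v}\Omega$. This form vanishes on $TU$, so $\zeta_v$ comes from $\Delta$. Evaluating it on $\xi$ gives $\xi\zeta_v=\zeta_v$.

The flow of $\eta_v$ preserves each fiber of $h$, so $\eta_v$ is tangent to the smooth locus of that fiber. The smooth locus is isotropic, so $d\zeta_v$ vanishes on it. The last assertion holds because $A_b$ is Lagrangian in $V$.
\end{proof}

Let $\widehat\omega$ be the $\TT$-average of $\omega_I|_V$. On $A_b$ it is the flat K\"ahler form in the class of $\omega_I$, so it is given by a nondegenerate alternating form $\omega_0$ on $\Lambda_\RR$ that does not depend on $b$. There is a unique smooth real function $\phi$ on $V$ that has mean zero on each fiber and satisfies
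$$\omega_I=\widehat\omega+i\partial\overline\partial\phi\quad\text{on each } A_b.$$
Use a holomorphic section of $q$ to write $V=\Delta\times\TT$, and let $\phi_\gamma(b)$, for $\gamma\in\Hom(\Lambda,\ZZ)$, be the Fourier coefficients of $\phi$. They are real analytic in $b$, as one sees by solving the Laplace equation for $\phi$ term by term. Define
$$N=\{v\in\Lambda_\RR\mid \eta_v\phi=0\text{ on }V\}=\bigcap_{\phi_\gamma\not\equiv0}\ker\gamma.$$
This is a rational subspace of $\Lambda_\RR$.

\begin{lemma}\label{lemma: Killing}
For $v\in N$, the vector field $\eta_v$ preserves $g$, $I$, $J$ and $K$.
\end{lemma}

\begin{proof}
It suffices to show that $\beta=\omega_I-\widehat\omega-i\partial\overline\partial\phi$ vanishes on $V$, since $\eta_v$ then preserves $\omega_I$ as well as $I$ and $\Omega$. The form $\beta$ is real, closed and of type $(1,1)$. It has average zero and restricts to zero on the fibers.

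Let $w$ be a $\TT$-invariant lift, of type $(1,0)$, of a holomorphic vector field on $\Delta$. The flows of the real and imaginary parts of $w$ map fibers to fibers, so the Lie derivative of $\beta$ along $w$ restricts to zero on $A_b$. Hence $\iota_w\beta|_{A_b}$ is a closed $(0,1)$-form on a complex torus. Such a form is translation invariant, and this one has average zero, so it vanishes. It follows that $\iota_{\eta_u}\beta=0$ for all $u\in\Lambda_\RR$. As $\beta$ is closed, it is $\TT$-invariant, and therefore zero.
\end{proof}

The next proposition shows that, away from a closed set, the translations normal to a special submanifold must be isometries.

\begin{prop}\label{prop: open set}
There is a nonempty open subset $V'\subseteq V$ with the following property. Let $y\in V'$, put $b=q(y)$, and let $S\subseteq Z$ be a special manifold containing $(a,y)$. Then
$$R=\{v\in\Lambda_\RR\mid \eta_v\text{ is orthogonal to }T_{(a,y)}S\}$$
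is an $I_b$-stable subspace of $N$. Moreover, $\zeta_v(y)=0$ for all $v\in R$, and $\dim S\geq2e-2\dim R$.
\end{prop}

\begin{proof}
\emph{Step 1: the set $V'$.} For $b\in\Delta$, define $w(b)\in\Lambda_\RR$ by $\omega_0(w(b),v)=\re\zeta_v(b)$ for all $v$. Choose a linear complement $N'$ of $N$ in $\Lambda_\RR$. Let $\Sigma$ be the set of $y\in V$ such that, for some nonzero $v\in N'$, the function $\eta_v\phi$ is constant on the orbit $y+\RR\,w(q(y))$. Since $v$ can be taken in a sphere, $\Sigma$ is closed.

For $\gamma\neq0$ we have $\gamma(w(b))=\re\zeta_v(b)$ with some $v\neq0$ independent of $b$, and this is a nonconstant function of $b$. So we can choose $b$, outside countably many proper real analytic subsets, such that $\gamma(w(b))\neq0$ for all $\gamma\neq0$, and $\phi_\gamma(b)\neq0$ whenever $\phi_\gamma\not\equiv0$. The orbits of $\RR\,w(b)$ are then dense in $A_b$. If $\eta_v\phi$ is constant on one of them, then it is constant on $A_b$, hence zero there, and so $v\in N$. Thus $\Sigma\cap A_b=\emptyset$. We put $V'=V\smallsetminus\Sigma$.

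\emph{Step 2: projecting $S$ to $V$.} Let $y$, $b$ and $S$ be as in the statement. We regard $S$ as a germ in $U\times V$ at $(0,y)$. As in Lemma~\ref{lemma: manifolds}(c), the projection $r\colon S\to V$ has constant rank. Its image is a germ $P$ of a hyperk\"ahler submanifold at $y$.

At a general point $s\in S$, the tangent space $L$ to the fiber of $h|_S$ is Lagrangian in $T_sS$, by Corollary~\ref{cor: integrable}. By Lemma~\ref{lemma: periods}, every $d\zeta_v$ vanishes on $L$, so $dr(L)\subseteq\ker dq$. The kernel of $dr$ is symplectic, so it meets $L$ in at most half its dimension. Therefore
$$\dim(TP\cap\ker dq)\geq\tfrac12\dim P$$
on a dense subset of $P$, and by semicontinuity on all of $P$. Equality holds because $\ker dq$ is isotropic. So $q|_P$ has constant rank $\frac12\dim P$, and $F=P\cap A_b$ is a germ of a complex submanifold of dimension $\frac12\dim P$.

For a quaternionic subspace, the orthogonal complements for $g$ and for $\Omega$ agree. Hence, for $z\in F$, the vector $\eta_v(z)$ is orthogonal to $T_zP$ if and only if $d\zeta_v$ vanishes on $T_bq(P)$. This condition does not depend on $z$, and for $z=y$ it defines $R$. It follows that $R$ is $I_b$-stable of dimension $e-\frac12\dim P$, which gives the bound on $\dim S$. It also follows that $T_zF$ is the $g$-orthogonal complement of $R$ in $T_zA_b$. Since $\xi$ is tangent to $S$, we have $\zeta_v(y)=\Omega(\xi,\eta_v)=0$ for $v\in R$. It remains to show that $R\subseteq N$.

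\emph{Step 3: $F$ is linear.} Identify the universal cover of $A_b$ with $(\Lambda_\RR,I_b)$, with origin at $y$, and choose a complex linear complement $D_0$ of $R$. At a point $z$, the $g$-orthogonal complement of $R$ is the graph of a linear map $G_z\colon D_0\to R$. This map is real analytic and periodic in $z$, hence bounded. For $u\in D_0$, let $\psi(u)$ be the value at time $1$ of the solution of
$$x'(t)=G_{tu+x(t)}(u),\qquad x(0)=0.$$
Then $\psi\colon D_0\to R$ is real analytic and $|\psi(u)|\leq c|u|$. Near $0$, the graph of $\psi$ is $F$. So $\psi$ is holomorphic near $0$, hence everywhere, and it is linear by Liouville's theorem. Let $D$ be its graph. By analytic continuation from $F$, we have $\omega_I(\eta_v,\eta_u)=0$ at all points of $D$, for all $v\in R$ and $u\in D$.

\emph{Step 4: conclusion.} Let $v\in R$, and let $f$ be the restriction to $D$ of the derivative of $\phi$ along the $(1,0)$-part of $v$. On $A_b$ we have $\omega_I=\omega_0+i\partial\overline\partial\phi$. So Step 3 says that $\overline\partial f$ is a constant form on $D$, namely a nonzero multiple of the $(0,1)$-part of $\omega_0(v,\cdot)|_D$. Since $f$ is bounded, it is the sum of an antilinear function and an entire function of linear growth. Thus $f$ is real affine and bounded, hence constant.

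We conclude that $\eta_v\phi=2\re f$ is constant on $D$, and that $\omega_0(R,D)=0$. By dimensions, $D$ is the $\omega_0$-orthogonal complement of $R$. As $\zeta_v(b)=0$ for all $v\in R$, the vector $w(b)$ lies in $D$. So for $v\in R$, the function $\eta_v\phi$ is constant on $y+\RR\,w(b)$. This function depends only on the component of $v$ in $N'$. Since $y\notin\Sigma$, that component is zero.
\end{proof}

\subsection{The flat factor}\label{subsec: flat}

We now show that the functions $\zeta_v$ with $v\in N$ are governed by algebraic functions in each realization.

\begin{lemma}\label{lemma: finite monodromy}
There is a connected finite unramified cover $\tZ\to Z$, together with a lift of $\Psi$, such that $\eta_v$ and $\zeta_v$ extend to $\tZ$ for all $v\in N$. The extension of $\zeta_v$ is a regular function on $\tZ_\Dol$, and $|\zeta_v|\leq c|h|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma: Killing}, $\eta_v$ is a Killing field on $U\times V$. A germ of a Killing field on a real analytic Riemannian manifold can be continued analytically along every path \cite{Nom60}. By Corollary~\ref{cor: integrable}(c), applied to $Z\subseteq M$, there is a point $z_0\in Z$ with $h(z_0)=0$. Let $\eta$ be a continuation of $\eta_v$ to a neighborhood of $z_0$, and put $\zeta=\Omega(\xi,\eta)$.

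The identities \eqref{eq: zeta} persist, so $\zeta$ is locally constant on the fibers of $h$, as in Lemma~\ref{lemma: periods}. Hence all fibers of $(h,\zeta)$ have pure dimension $\frac12\dim Z$. By Remmert's rank theorem \cite[Section~V.6]{Loj91}, the image under $(h,\zeta)$ of a suitable neighborhood of $z_0$ is a locally analytic set. It meets the line $h=0$ in a countable set. By the Weierstrass preparation theorem, $\zeta$ therefore satisfies an equation
\begin{equation}\label{eq: integral}
\zeta^m+a_1(h)\zeta^{m-1}+\dots+a_m(h)=0,
\end{equation}
with $a_j$ holomorphic near $0$. Since $\xi\zeta=\zeta$, the part of weight $m$ of this equation holds by itself. So we may take $a_j$ to be a polynomial that is homogeneous of weight $j$.

Equation \eqref{eq: integral} now holds for every branch of $\zeta_v$ on $Z$. So there are finitely many branches, and they satisfy $|\zeta_v|\leq c|h|$. The branches of $\eta_v$ are determined by those of $\zeta_v$. Applying this to a basis of $N$ gives the cover $\tZ$. On it, $\zeta_v$ is holomorphic and integral over the regular functions, hence regular.
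\end{proof}

By the Riemann existence theorem and the invariance of the \'etale fundamental group, $\tZ$ is a variety over $k$ in each realization. Its $k$-points are the points above those of $Z$. We identify $V$ with its lift, and let $\tY$ be the component of the preimage of $\{a\}\times Y$ that contains it.

\begin{lemma}\label{lemma: parallel}
The subspace $N\cap I_bN$ and its complex structure $I=I_b$ do not depend on $b$. For $v$ in this subspace, $\eta_v$ is parallel and $\zeta_{Iv}=i\zeta_v$.
\end{lemma}

\begin{proof}
Transporting $v$ along a loop in $B$ amounts to continuing $\eta_v$ along a loop in $Y^\circ$. By Lemma~\ref{lemma: finite monodromy}, a subgroup of finite index in $\pi_1(B)$ therefore acts trivially on $N$. By the theorem of the fixed part \cite[4.1.2]{Del71}, the invariants of this subgroup in $\Lambda_\RR$ are stable under $I_b$, and $I_b$ is constant on them. This proves the first claim, and shows that $\eta_{Iv}=I\eta_v$ and $\zeta_{Iv}=i\zeta_v$.

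The endomorphism $\nabla\eta_v$ is skew and commutes with $I$, so $I\nabla\eta_v$ is symmetric. It is also skew, because $I\eta_v$ is a Killing field. So it is zero.
\end{proof}

Let $N_0$ be the largest rational $I$-stable subspace of $N\cap I_bN$. For $v\in N$, the form $\iota_{\eta_v}\omega_I$ on $\tZ$ is closed. We let $\vartheta_v$ be a multivalued real primitive, depending linearly on $v$.

The gradients of $\vartheta_v$, $\re\zeta_v$ and $\im\zeta_v$ are $I\eta_v$, $-J\eta_v$ and $-K\eta_v$. On $V$, the first is tangent to the fibers of $q$ and the other two are normal to them. Hence:
\begin{equation}\label{eq: independent}
\parbox{0.85\textwidth}{As $v$ runs through a basis of $N$, the forms $d\vartheta_v$ and $d\re\zeta_v$ are linearly independent at each point of $V$. So are the forms $d\vartheta_v$ and $d\im\zeta_v$.}
\end{equation}

\begin{lemma}\label{lemma: Betti}
We have $d\vartheta_v(I\xi)=0$ for $v\in N$. There is a constant $\kappa>0$ such that, for every $v\in N\cap\Lambda$, the function
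$$\chi_v=\exp\big(\kappa(\im\zeta_v-i\vartheta_v)\big)$$
is single-valued, and is an invertible regular function on $\tZ_\Be$.
\end{lemma}

\begin{proof}
By \eqref{eq: zeta}, $\eta_v$ commutes with $\xi$, and hence with $I\xi$. It also preserves $\omega_I$, so it preserves $d\mu$, and $\eta_v\mu$ is constant. This constant is zero, as one sees at a maximum of $\mu$ on $A_b$. Thus $d\vartheta_v(I\xi)=\pm\eta_v\mu=0$.

Let $v\in N\cap\Lambda$, and let $\tZ^\circ$ be the preimage of the open set $Z^\circ$ given by Corollary~\ref{cor: integrable}(b) for $Z\subseteq M$. On $\tZ^\circ$, the field $\eta_v$ is tangent to the compact fibers of $h$, so it is complete. Its flow at time $1$ is real analytic and is the identity on a nonempty open set. So $\eta_v$ generates a circle action on $\tZ^\circ$.

Every loop in $\tZ$ can be moved into $\tZ^\circ$. Up to sign, the period of $\vartheta_v$ along it is the integral of $\omega_I$ over the torus that it sweeps out. By (M1), and since $H_1(\tZ,\ZZ)$ is finitely generated, there is a $\kappa$ such that all these periods lie in $2\pi\kappa^{-1}\ZZ$. The function $\chi_v$ is then single-valued. It is $J$-holomorphic, because
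\begin{equation}\label{eq: dlog}
d\log\chi_v=-\kappa\,\iota_{\eta_v}(\omega_K+i\omega_I).
\end{equation}

By Lemmas~\ref{lemma: finite monodromy} and~\ref{lemma: estimates}(c), we have $\big|\log|\chi_v|\big|\leq c(1+\log\|\rho\|)$. Consider the elementary symmetric functions of the values of $\chi_v$ on the sheets of $\tZ\to Z$. Pulled back to the preimage of $Z$ in the affine variety of matrix representations, they are holomorphic and bounded by a polynomial in the coordinates. So they are regular. Hence $\chi_v$ is regular, and so is its inverse $\chi_{-v}$.
\end{proof}

For the de Rham realization we use the twistor space. As $Z$ is a hyperk\"ahler submanifold, $\C\times Z$ is a complex submanifold of $M_\Hod$, and this makes $\C\times\tZ$ a complex manifold. Since $\C\times Z$ is stable under the circle, the holomorphic vector field $\epsilon$ generating the $\C^*$-action is tangent to it.

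\begin{lemma}\label{lemma: de Rham}
A meromorphic function $f$ on $\C\times\tZ$ with $\epsilon f=0$ restricts to a rational function on $\{1\}\times\tZ=\tZ_\dR$.
\end{lemma}

\begin{proof}
Let $W\subseteq\Mb$ be special. By (M4), every point of $\C\times W$ is the image of a point of $\C\times W'$, for a special manifold $W'$ mapping into $W$. As $\epsilon$ is tangent to $\C\times W'$, the point remains in $\C\times W$ under all elements of $\C^*$ near $1$. The same holds for the complement of $W$. So $\C\times W$ is stable under $\C^*$, and $\C^*\times W=\C^*\cdot W_\dR$ is constructible.

Let $\overline Z$ be the closure of $Z$ in $\Mb$. Taking closures, we see that $\C\times\overline Z$ and $\C\times(\overline Z\smallsetminus Z)$ are closed subvarieties of $\Mb_\Hod$. The second has codimension at least two in the first, because special sets have even dimension.

Remove $\{0\}\times h^{-1}(0)$ from $\C\times\overline Z$, and let $Q$ be the quotient by $\C^*$. By (M5), $Q$ is a complete variety containing $Z_\dR$ as an open subset. The part $Q^\circ$ coming from $\C\times Z$ is normal, and its complement has codimension at least two. The elementary symmetric functions of the values of $f$ on the sheets of the cover are $\C^*$-invariant, so they descend to meromorphic functions on $Q^\circ$. By Levi's extension theorem they extend to the normalization of $Q$, and so they are rational. Thus the restriction of $f$ to $\tZ_\dR$ is meromorphic and algebraic over the function field, hence rational.
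\end{proof}

The last ingredient is elementary. It is a form of the density of ad-open sets used in \cite{FW22}.

\begin{lemma}\label{lemma: additive}
Let $F$ be an irreducible variety over $k$, and let $f_1,\dots,f_m$ be regular functions on $F_\C$ that are linearly independent over $\QQ$. Then the points $y\in F(k)$ at which $f_1(y),\dots,f_m(y)$ are linearly independent over $\QQ$ are dense in $F(\C)$.
\end{lemma}

\begin{proof}
We may assume that $F$ is affine, with a finite surjective morphism $x\colon F\to\mathbb{A}^d$. Write $f_j=\sum_lc_lf_{jl}$, where $f_{jl}\in k[F]$ and the $c_l\in\C$ are linearly independent over $k$. It suffices to find a dense set of $k$-points at which no nonzero element $f$ of the $\QQ$-span of the $f_{jl}$ vanishes.

Let $k_1\subseteq k$ be a finitely generated field that contains $i$ and over which $F$, $x$ and the $f_{jl}$ are defined. The norms of the functions $f$ are nonzero polynomials in $k_1[x_1,\dots,x_d]$, and their degrees are bounded by some $\delta$. None of them vanishes at a point $b\in k^d$ such that each $b_j$ has finite degree greater than $\delta$ over $k_1(b_1,\dots,b_{j-1})$. Such points are dense in $\C^d$: over any finitely generated field there are algebraic numbers of large degree, and we may add elements of $\QQ(i)$ to them. The points of $F$ above these $b$ form the required set.
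\end{proof}

\begin{prop}\label{prop: points}
Let $\bullet$ be a realization with $a\in M_{1,\bullet}(k)$. Then every nonempty open set $V'\subseteq V$ contains a point $y\in M_{2,\bullet}(k)$ such that $\zeta_v(y)\neq0$ for all nonzero $v\in N_0\cap\Lambda$.
\end{prop}

\begin{proof}
The variety $\tY_\bullet$ is defined over $k$, and the $k$-points of any variety over $k$ are dense in its complex points. So we may assume $N_0\neq0$.

\emph{The Dolbeault case.} By Lemma~\ref{lemma: finite monodromy}, the $\zeta_v$ are regular on $\tY_\Dol$, and they are nonzero for $v\neq0$. Apply Lemma~\ref{lemma: additive}.

\emph{The Betti case.} Let $v_1,\dots,v_m$ be a basis of $N\cap\Lambda$. The group of units modulo constants does not change under extension of an algebraically closed field. So $\chi_{v_j}=c_ju_j$ on $\tY_\Be$, where $c_j\in\C^*$ and $u_j$ is defined over $k$. By \eqref{eq: independent}, the map $u=(u_1,\dots,u_m)$ is a submersion on $V$, so $u(V')$ is open.

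Choose $w\in u(V')$ with coordinates in $\QQ(i)$. The rational numbers in any neighborhood of $1$ generate a group of infinite rank. So after multiplying the coordinates of $w$ by such numbers, we may assume that the $|c_jw_j|$ are multiplicatively independent. The fiber $u^{-1}(w)$ is defined over $k$ and meets $V'$, so it has a $k$-point $y\in V'$. The numbers $\kappa\im\zeta_{v_j}(y)=\log|c_jw_j|$ are then linearly independent over $\QQ$.

\emph{The de Rham case.} For $v\in N_0$, consider the multivalued function
$$\ell_v=\zeta_v+2t\,\vartheta_v-t^2\,\overline{\zeta_v}$$
on $\C\times\tZ$. It is polynomial in $t$, and its differential along $\{t\}\times\tZ$ is $-\iota_{\eta_v}\Omega_t$. So it is holomorphic. By \eqref{eq: zeta} and Lemma~\ref{lemma: Betti}, $\ell_v/t$ is locally invariant under the circle, and so is killed by $\epsilon$. Since $\zeta_{Iv}=i\zeta_v$, the function
$$\alpha_v=\frac{\ell_v+i\ell_{Iv}}{2t}=\vartheta_v+i\vartheta_{Iv}-t\,\overline{\zeta_v}$$
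is holomorphic also at $t=0$, and is antilinear in $v$.

Let $A$ be the space of antilinear forms on $N_0$, modulo those whose real part maps $N_0\cap\Lambda$ into $2\pi\kappa^{-1}\ZZ$. This complex torus is isomorphic to the dual of the subtorus $N_0/(N_0\cap\Lambda)$ of $A_b$, so it is an abelian variety. The $\alpha_v$ define a holomorphic map $\alpha\colon\C\times\tZ\to A$ that is constant along $\epsilon$. By Lemma~\ref{lemma: de Rham}, it restricts to a morphism $\tZ_\dR\to A$. At $t=1$ we have $\re\alpha_v=\vartheta_v-\re\zeta_v$, so $\alpha$ is a submersion on $V$ by \eqref{eq: independent}.

Choose a $k$-point $y_0\in V'$, and let $F$ be the irreducible component through $y_0$ of the fiber of $\alpha|_{\tY}$. This map factors through the Albanese variety of $\tY_\dR$, whose abelian subvarieties are all defined over $k$. Hence $F$ is defined over $k$.

We claim that $\zeta_v|_F$ is regular for the de Rham structure. The periods of $\ell_v/2t$ are those of $\vartheta_v$, so they are pulled back from a class in $H^1(A,\C)$. This class is the class of $d\psi$ for a meromorphic function $\psi$ on the universal cover of $A$ that is holomorphic above $\alpha(y_0)$. Indeed, we can take a combination of linear forms and logarithmic derivatives of a nondegenerate theta function. Then $\ell_v/2t-\psi\circ\alpha$ is single-valued, meromorphic and killed by $\epsilon$. By Lemma~\ref{lemma: de Rham} it is rational on $\tZ_\dR$, and it is regular along $F$. On $F$, both $\psi\circ\alpha$ and $\vartheta_v-\re\zeta_v$ are locally constant, and $\ell_v/2=\vartheta_v+i\im\zeta_v$. So this regular function differs from $\zeta_v$ by a constant, which proves the claim.

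By \eqref{eq: independent}, $\zeta_v|_F$ is nonconstant for $v\neq0$. Lemma~\ref{lemma: additive} now gives the required point in $F\cap V'$.
\end{proof}

\subsection{Existence of generic points}

\begin{theo}\label{theo: generic}
Let $W\subseteq M_1\times M_2$ be special, let $\bullet$ be a realization, and let $a\in M_{1,\bullet}(k)$ satisfy $W_a\neq\emptyset$. Then there is a point $y\in W_a\cap M_{2,\bullet}(k)$ with $\dim(y/a)=\dim W_a$.
\end{theo}

\begin{proof}
We first find a $k$-point $y\in W_a$ with the weaker property
\begin{equation}\label{eq: weak}
\dim(a,y)\geq\dim W_a.
\end{equation}
This is clear if $\dim W_a=0$. Otherwise, let $a$ be generic in $Z_1$, and partition $W\cap p^{-1}(Z_1)$ into special manifolds. One of them, say $Z$, satisfies $\dim Z_a=\dim W_a=2e$, and $p|_Z$ has rank $\dim(a)$. So the preceding subsections apply to a component $Y$ of $Z_a$.

Take $V'$ as in Proposition~\ref{prop: open set} and $y\in V'$ as in Proposition~\ref{prop: points}. Let $S\subseteq Z$ be a special manifold in which $(a,y)$ is generic, and let $R$ be the associated subspace. It suffices to show that $R=0$.

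We have $R\subseteq N\cap I_bN$, so $\eta_v$ is parallel for $v\in R$ by Lemma~\ref{lemma: parallel}. Since $S$ is totally geodesic, such an $\eta_v$ is normal to $S$ along its whole germ at $(a,y)$. So $R$ is the set of all $v\in N$ with this property. Let $v_1,\dots,v_m$ be a basis of $N\cap\Lambda$, and let $\widetilde S$ be the component of the preimage of $S$ in $\tZ$ that contains the germ. By \eqref{eq: dlog}, the vector $\sum x_jv_j$ lies in $R$ if and only if
$$\sum_jx_j\,d\log\chi_{v_j}=0\quad\text{on }\widetilde S.$$
By Lemma~\ref{lemma: Betti}, the $\chi_{v_j}$ are rational functions on a smooth compactification of $\widetilde S_\Be$. Taking residues, the displayed condition implies $\sum x_j\operatorname{div}(\chi_{v_j})=0$. The converse holds too, because the latter condition defines a rational subspace, and for integers $x_j$ it says that $\prod\chi_{v_j}^{x_j}$ is constant.

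Thus $R$ is rational and $I$-stable, so $R\subseteq N_0$. Since $\zeta_v(y)=0$ for all $v\in R$, the choice of $y$ forces $R\cap\Lambda=0$. Hence $R=0$, and \eqref{eq: weak} holds.

To deduce the theorem, put $d=\dim W_a$ and choose $m>\dim(a)$. Apply \eqref{eq: weak} to the $m$-fold fiber power of $W$ over $M_1$. This gives $k$-points $y_1,\dots,y_m\in W_a$ with $\dim(a,y_1,\dots,y_m)\geq md$. Let $(a,y_j)$ be generic in $S_j$. Lemma~\ref{lemma: dimension}(b), applied to the fiber product of the $S_j$, gives
$$md\leq\dim(a)+\sum_{j=1}^m\dim(y_j/a).$$
Each term of the sum is at most $d$, and $\dim(a)<m$. So some $y_j$ satisfies $\dim(y_j/a)=d$.
\end{proof}

\section{Comparison of the fundamental groups}

We now match the simple objects of two realizations by a back-and-forth argument. The matching is then extended to all objects by means of prime models. For the model theory that we use, see \cite[Chapters 4 and 6]{Mar02}. We fix representatives for the countably many isomorphism classes of curves and of pointed varieties over $k$.

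\subsection{Simple objects}

\begin{prop}\label{prop: matching}
Let $\bullet$ and $\circ$ be two realizations. There are bijections
$$\beta\colon M_\bullet(C,n)(k)\to M_\circ(C,n)(k),$$
one for each pair $(C,n)$, such that every finite tuple $a$ lies in the same special sets as $\beta(a)$.
\end{prop}

\begin{proof}
Suppose that $a\in M_{1,\bullet}(k)$ and $a'\in M_{1,\circ}(k)$ lie in the same special sets, so that $\dim(a)=\dim(a')$. Given $y\in M_\bullet(C,n)(k)$, let $(a,y)$ be generic in $Z$. The special set $p(Z)$ contains $a$, hence $a'$. By Lemma~\ref{lemma: dimension}(b), $Z_{a'}$ has dimension $\dim(y/a)$. Theorem~\ref{theo: generic} gives a point $y'\in Z_{a'}\cap M_\circ(C,n)(k)$ with $\dim(y'/a')=\dim(y/a)$. Then $(a',y')$ is generic in $Z$, and so lies in the same special sets as $(a,y)$.

The same argument applies with $\bullet$ and $\circ$ exchanged. Starting from the empty tuple and alternating between the two sides, we exhaust the countably many $k$-points on each. The resulting correspondence is a bijection because diagonals are special.
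\end{proof}

\subsection{Tannakian categories as first order structures}

For an algebraically closed field $k'\supseteq k$ and a realization $\bullet$, we define a many-sorted structure $\cT_\bullet(k')$. Its language is countable and does not depend on $\bullet$ or $k'$.

One sort is the field $k'$, with a constant for each element of $k$. For each pointed variety $(X,x)$ and each $n\geq1$ there are two further sorts. These are the set $\cR_n(X,x)=\cR^\bullet_n(X,x)(k')$ of framed objects, and the set $\cS_n(X,x)$ of isomorphism classes of simple objects of rank $n$. The language has symbols for
\begin{itemize}
\item the relation on $\cR_n\times\cR_m\times(k')^{m\times n}$ which says that a matrix is the fiber of a morphism between two framed objects;
\item the unit object in $\cR_1$, and the tensor product $\cR_n\times\cR_m\to\cR_{nm}$ with the product basis;
\item the pullback maps along all morphisms of pointed varieties;
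\item the map sending a framed simple object to its class in $\cS_n$.
\end{itemize}

The fiber functors are exact and faithful. So injections, surjections and exact sequences can be read off from matrices, and simplicity and isomorphism are definable. The group $\pi^\bullet(X_{k'},x)$ consists of the families of invertible matrices, indexed by framed objects, that respect morphisms, tensor products and the unit. Therefore an isomorphism $\cT_\bullet(k')\to\cT_\circ(k')$ that is the identity on $k'$ induces isomorphisms $\pi^\bullet(X_{k'},x)\simeq\pi^\circ(X_{k'},x)$, natural in $(X,x)$.

By (T1) and generic base change for $\Hom$ in families, all the listed relations are constructible over $k$. So $\cT_\bullet(k')$ is interpreted in the field $k'$ by formulas over $k$ that do not depend on $k'$. It follows that its theory is $\omega$-stable, and that $\cT_\bullet(k)$ is an elementary substructure of $\cT_\bullet(k')$.

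By (T2), the three structures $\cT_\bullet(\C)$ are identified with a single structure $\cT(\C)$, by isomorphisms that are the identity on $\C$. Scaling the Higgs field gives an action of $\C^*$ on $\cT(\C)$ by automorphisms.

\begin{lemma}\label{lemma: minimal}
An elementary substructure $\cT'$ of $\cT_\bullet(k)$ that contains all the sorts $\cS_n(X,x)$ is equal to $\cT_\bullet(k)$.
\end{lemma}

\begin{proof}
Call an object \emph{present} if one of its framings lies in $\cT'$. A framed subobject or quotient of a framed object $E$ is determined by $E$ and a matrix over $k$, and all elements of $k$ are named. So if $E$ is present, then all framings of all nonzero subquotients of $E$ lie in $\cT'$.

Simple objects are present, since their classes lie in $\cT'$ and $\cT'$ is elementary. By induction on the length, it remains to show that an extension of a present object $E''$ by a present object $E'$ is present.

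The space $\operatorname{Ext}^1(E'',E')$ is finite dimensional, as it is computed by the first Betti, de Rham or Dolbeault cohomology group of $X$. Let $G$ be the direct sum of the split extension and of extensions that represent a basis. By the construction of the Baer sum, every extension of $E''$ by $E'$ is a subquotient of $G$. This is a first order property of $(G,E',E'')$. So some present object $G$ has it too, and all the extensions are present.
\end{proof}

\subsection{The Riemann--Hilbert correspondence over algebraically closed fields}

\begin{theo}\label{theo: main}
Let $k'$ be an algebraically closed field containing $k$. For the pointed varieties $(X,x)$ over $k$, there are isomorphisms
$$\pi^\dR(X_{k'},x)\simeq\pi^\Be(X_{k'},x)\simeq\pi^\Dol(X_{k'},x)$$
of proalgebraic groups over $k'$ that are natural in $(X,x)$.
\end{theo}

\begin{proof}
Let $\bullet$ and $\circ$ be two realizations. We must find an isomorphism $\cT_\bullet(k')\to\cT_\circ(k')$ that is the identity on $k'$.

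Suppose first that $k'$ is countable. Extending the embedding $k\to\C$ to $k'$ and replacing $k$ by $k'$, we may assume that $k'=k$. For each $X$, choose a morphism $C\to X$ over $k$, from a curve of genus at least two, that is surjective on topological fundamental groups. By the Lefschetz theorem, a smooth complete intersection curve of large degree in $X\times\mathbb{P}^2$ will do.

Pullback to $C$ preserves simplicity and is injective on isomorphism classes. This is clear in the Betti realization, and follows in the others from (T2). So it embeds the sort $\cS_n(X,x)$ of $\cT(\C)$ in $M(C,n)$. In each realization, the embedding is induced by a morphism over $k$ on the locus of simple objects in $\cR_n^\bullet(X,x)$. Hence the points of the image that lie in $M_\bullet(C,n)(k)$ are exactly those coming from $\cT_\bullet(k)$.

Consider a subset of a finite product of sorts $\cS_n(X,x)$ that is defined in $\cT(\C)$ by a formula without parameters. Its image in the corresponding space $M$ is constructible over $k$ in each realization, by quantifier elimination for algebraically closed fields. It is stable under $\C^*$, since $\C^*$ acts by automorphisms. So it is special.

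The bijections $\beta$ of Proposition~\ref{prop: matching} therefore restrict to an elementary bijection from the union $\cS$ of the sorts $\cS_n(X,x)$ in $\cT_\bullet(k)$ to the corresponding union in $\cT_\circ(k)$. As the theory is $\omega$-stable, there is an elementary substructure of $\cT_\bullet(k)$ that is prime over $\cS$. By Lemma~\ref{lemma: minimal}, it is all of $\cT_\bullet(k)$. So $\beta$ extends to an elementary embedding $\cT_\bullet(k)\to\cT_\circ(k)$, which is surjective by Lemma~\ref{lemma: minimal} again. It is the identity on $k$, because the elements of $k$ are named.

Now suppose that $k'$ is uncountable. Then $\cT_\bullet(k')$ and $\cT_\circ(k')$ are saturated of cardinality $|k'|$, since they are interpreted in the saturated field $k'$. Both are elementarily equivalent to $\cT(\C)$, so they are isomorphic. An isomorphism induces some automorphism $\tau$ of $k'$ over $k$. Composing it with the automorphism of $\cT_\circ(k')$ induced by $\tau^{-1}$ completes the proof.
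\end{proof}

We end with three consequences. The last one applies to Serre's examples \cite{Ser64} of conjugate varieties whose topological fundamental groups are not isomorphic.

\begin{cor}\label{cor: applications}
Let $(X,x)$ be a pointed variety over $k$, let $k'\supseteq k$ be algebraically closed, and put $\Gamma=\pi_1(X(\C),x)$.
\begin{enumerate}[(a)]
\item A linear algebraic group $G$ over $k'$ is the differential Galois group of an integrable connection on $X_{k'}$ if and only if there is a homomorphism $\Gamma\to G(k')$ with Zariski dense image.
\item Up to equivalence, the tannakian category of integrable connections on $X_{k'}$ depends only on $\Gamma$ and $k'$.
\item The topological fundamental groups obtained from the different embeddings of $k$ into $\C$ have isomorphic proalgebraic completions over $k$.
\end{enumerate}
\end{cor}

\begin{proof}
The differential Galois groups of connections on $X_{k'}$ are the algebraic quotients of $\pi^\dR(X_{k'},x)$. The algebraic quotients of $\pi^\Be(X_{k'},x)$ are the Zariski closures of the images of representations of $\Gamma$. So (a) and (b) follow from Theorem~\ref{theo: main}. For (c), note that $\pi^\dR(X,x)$ does not depend on the embedding.
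\end{proof}

\end{document}
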